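\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{exm}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\om}{\omega}
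\newcommand{\Om}{\Omega}
\newcommand{\sg}{\sigma}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\rk}{\operatorname{rank}}

\begin{document}

\title[Banach representations of arithmetic groups]
{Banach space representations and twisted group algebras of arithmetic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be an $S$-arithmetic subgroup of an absolutely simple adjoint group over a number field $K$, where the $K$-rank and the number of places in $S$ are both at least two. Examples are $SL_3(\Z[1/2])$ and $SL_3(\Z[\sqrt2])$. In this paper, we prove that a bounded representation $\pi$ of $G$ on an arbitrary Banach space either has finite image or satisfies $\|f\|_\infty\leq C\|\pi(f)\|$ for all $f\in\ell^1(G)$. For unitary $\pi$, this inequality says that $\pi$ weakly contains the regular representation. We deduce that every nonzero closed ideal of $\ell^1(G)$ has finite codimension and that spectral synthesis holds in $\ell^1(G)$. We also treat twisted convolution, and obtain the Wiener property for a family of non-symmetric twisted Orlicz algebras.
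\end{abstract}

\maketitle

One of the oldest problems in harmonic analysis is to describe the closed two-sided ideals of the group algebra $L^1(G)$ of a locally compact group $G$. Kernels of unitary representations are such ideals, and one would like to know how far they are from being all of them. A Banach $*$-algebra has the {\it Wiener property} if each proper closed ideal lies in the kernel of a topologically irreducible $*$-representation. It has {\it spectral synthesis} if each proper closed ideal is an intersection of such kernels. For $\ell^1(\Z)$, the first property is Wiener's theorem, and the second fails by a theorem of Malliavin.

The Wiener property holds for nilpotent groups \cite{Lu} and for compactly generated groups of polynomial growth \cite{Lo}. Over the latter groups, it was studied for weighted $L^p$-algebras by Yu. N. Kuznetsova and C. Molitor-Braun \cite{KM}, and for twisted Orlicz algebras by S. \"{O}ztop and E. Samei \cite{OS}. These works all pass through the symmetry of the algebra, and the limits of that approach are now understood. If $L^1(G)$ is symmetric, then $G$ is amenable \cite{SW}, and if $G$ is also discrete and finitely generated, then it is virtually nilpotent \cite{Om}. For semisimple groups the known results are negative. The Wiener property fails for non-compact connected semisimple Lie groups \cite[Appendix]{Le}. Recently M. Carter and J. T. White \cite{CW} showed that it fails for split semisimple groups over non-archimedean local fields, and they remarked that they knew of no non-amenable group having it.

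Arithmetic lattices in these groups, on the other hand, are very rigid when the rank is at least two. By a theorem of G. A. Margulis \cite{M}, their non-central normal subgroups have finite index. B. Bekka \cite{Be} and J. Peterson and A. Thom \cite{PT} strengthened this, for special linear groups, to a classification of traces. R. Boutonnet and C. Houdayer \cite{BH} proved that every weakly mixing unitary representation of an irreducible lattice in a center-free semisimple Lie group with all factors of higher rank weakly contains the regular representation; see \cite{BBHP} for $S$-arithmetic groups. These theorems rest on positivity and on von Neumann algebras, and they do not reach the closed ideals of $\ell^1(G)$. Such an ideal $I$ is not known in advance to be self-adjoint or to contain a nonzero finitely supported function, and nothing is known about the geometry of the Banach space $\ell^1(G)/I$.

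Our aim is to prove a rigidity theorem that is valid in every Banach space. Let $G$ be an $S$-arithmetic subgroup of an absolutely simple adjoint group of $K$-rank at least two over a number field $K$, and suppose that $|S|\geq2$. We show that a bounded representation $\pi$ of $G$ on a Banach space either has finite image or satisfies
$$\|f\|_\infty\leq C\|\pi(f)\| \ \ \ (f\in \ell^1(G))$$
for some $C>0$ (Theorem \ref{T:main}). The theorem also covers projective representations for a class of 2-cocycles that includes those of finite order. We obtain the same conclusion for $PSL_2(\Z[1/6])$, which does not have property (T), and for $PSL_n(\Z)$, $n\geq3$, when the space is super-reflexive (Section \ref{S:further}).

As a consequence, we determine all the closed ideals of $\ell^1(G)$. The nonzero proper ones are exactly the kernels of the representations of the finite quotients of $G$. Thus $SL_3(\Z[1/p])$ has spectral synthesis, although it is a lattice in $SL_3(\R)\times SL_3(\Q_p)$ and neither factor has even the Wiener property. We also obtain simple twisted group algebras, and twisted Orlicz algebras with the Wiener property (Section \ref{S:ideals}).

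The proof has two steps. We first show that a representation with infinite image weakly contains a large family of characters of a Heisenberg subgroup (Section \ref{S:characters}). We extend these characters to equivariant functionals on $\ell^1(G)$. If the functionals vanish on the big Bruhat cell, then they separate the identity from generic elements. If they do not vanish at some point $g$ of the cell, then an oscillation caused by the units of the ring allows us to separate $g$ from generic elements instead (Section \ref{S:rigidity}). This alternative takes the place of positivity. Several ingredients are classical. The use of spectra of abelian unipotent subgroups goes back to Kazhdan and is central in \cite{Be}. The identity \eqref{Eq:slide} is of the kind used by J.-P. Serre \cite{Ser} in the congruence subgroup problem for $SL_2$, and units play a related role in \cite{PT}. Averaging over conjugates is due to R. T. Powers \cite{Po}. We use the theorem of Margulis and do not reprove it.

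We do not determine the closed ideals of $\ell^1(SL_n(\Z))$, and we say nothing about cocompact lattices. In what follows, all Banach spaces are complex and all ideals are two-sided.

\section{Preliminaries}

In this section, we fix our notation and collect the facts about representations and algebraic groups that we need.

\subsection{Twisted group algebras and their representations}

Let $G$ be a countable discrete group, and let $\Om:G\times G\to\T$ be a normalized 2-cocycle. The twisted group algebra $\ell^1(G,\Om)$ is the space $\ell^1(G)$ with the product and the involution determined by
$$\delta_s\delta_t=\Om(s,t)\delta_{st} \ \ \text{and}\ \ \delta_s^*=\delta_s^{-1}\ \ \ (s,t\in G).$$
An {\bf $\Om$-representation} of $G$ on a nonzero Banach space $E$ is a norm bounded map $\pi:G\to B(E)$ such that $\pi(e)=1$ and $\pi(s)\pi(t)=\Om(s,t)\pi(st)$. It extends to a bounded homomorphism on $\ell^1(G,\Om)$. After passing to the equivalent norm $\sup_s\|\pi(s)x\|$ on $E$, we may and do assume that every $\pi(s)$ is an isometry.

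\begin{defn}
We call $\pi$ {\bf finite} if the normal subgroup $\{s\in G:\pi(s)\in\T1\}$ has finite index in $G$. We call $\pi$ {\bf dominant} if there is $C>0$ such that
$$\|f\|_\infty\leq C\|\pi(f)\| \ \ \ (f\in\ell^1(G,\Om)).$$
\end{defn}

By translation and density, $\pi$ is dominant as soon as
\begin{align}\label{Eq:dominant}
\inf\{\|\pi(f)\| : f \text{ is finitely supported and } f(e)=1\}>0.
\end{align}
A unitary $\pi$ is dominant exactly when the trace $f\mapsto f(e)$ extends to the C$^*$-algebra generated by $\pi(G)$, i.e. when $\pi$ weakly contains the regular $\Om$-representation.

Multiplying $\pi$ by a function $b:G\to\T$ with $b(e)=1$ changes $\Om$ by a coboundary and affects neither of the two properties. Hence, if the restriction of $\Om$ to a subgroup $H$ is a coboundary, we can arrange that $\Om=1$ on $H\times H$. We refer to this as {\it normalizing $\Om$ on $H$}.

\subsection{Bounded characters}

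Suppose that $\Om=1$ on $H\times H$. A character $\chi:H\to\T$ is {\bf $\pi$-bounded} if
$$\Big|\sum_{u\in H}f(u)\chi(u)\Big|\leq\|\pi(f)\| \ \ \ (f\in\ell^1(H)).$$
The set $\Sigma(H)$ of these characters is closed under pointwise limits, and the restriction of a $\pi$-bounded character to a subgroup is $\pi$-bounded. Another normalization on $H$ only multiplies $\Sigma(H)$ by a fixed character. In particular, for abelian $H$, the equality $\Sigma(H)=\widehat H$ does not depend on the normalization, and it passes to subgroups of $H$.

Let $\Bc_\pi$ be the weak$^*$ compact convex set of linear functionals $\varphi$ on $\ell^1(G,\Om)$ such that $|\varphi(f)|\leq\|\pi(f)\|$ for all $f$. For a character $\chi$ of $H$, we let $\Bc_\pi(\chi)$ consist of those $\varphi\in\Bc_\pi$ for which
$$\varphi(\delta_uf\delta_{u'})=\chi(uu')\varphi(f)\ \ \ (u,u'\in H,\ f\in\ell^1(G,\Om)).$$

\begin{lem}\label{L:bounded}
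Suppose that $\Om=1$ on $H\times H$. Then:\\
$(i)$ If $H$ is abelian, $y\in H$, and $\chi(y)=1$ for all $\chi\in\Sigma(H)$, then $\pi(y)=1$;\\
$(ii)$ If $H$ is nilpotent and $\chi\in\Sigma(H)$, then there is $\varphi\in\Bc_\pi(\chi)$ with $\varphi(\delta_e)=1$.
\end{lem}

\begin{proof}
(i) The set $\Sigma(H)$ is the Gelfand spectrum of the closure of $\pi(\ell^1(H))$. Hence the spectrum of $\pi(y)$ is $\{1\}$. By a theorem of Gelfand \cite{Ge}, an invertible isometry with spectrum $\{1\}$ is the identity.

(ii) By the Hahn--Banach theorem, the extensions of $\chi$ that belong to $\Bc_\pi$ form a nonempty compact convex set. The continuous affine maps $\varphi\mapsto\overline{\chi(uu')}\varphi(\delta_u\,\cdot\,\delta_{u'})$ preserve this set and form a nilpotent, hence amenable, group. Therefore they have a common fixed point.
\end{proof}

\subsection{Arithmetic groups}\label{S:arithmetic}

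Our references are \cite{Bo} and \cite{M}. From now on, $K$ is a number field, $S$ is a finite set of places of $K$ containing the archimedean ones, and $R$ is the ring of $S$-integers. The rings $R/MR$, $M\in\N$, are finite. By Dirichlet's theorem, $R$ has a unit of infinite order exactly when $|S|\geq2$.

Let $\bG$ be a connected, absolutely simple, adjoint $K$-group with $\rk_K\bG\geq1$, and let $\fg$ be its Lie algebra over $K$. Let $\fg_R$ be the $R$-span of a basis of $\fg$, and let $\bG(R)$ be its stabilizer in $\bG(K)$. We fix an $S$-arithmetic subgroup $G$, i.e. a subgroup of $\bG(K)$ commensurable with $\bG(R)$. The following facts are standard.

(A1) $G$ is finitely generated and Zariski dense in $\bG$.

(A2) If $\sum_{v\in S}\rk_{K_v}\bG\geq2$, then every nontrivial normal subgroup of $G$ has finite index \cite[Chapter VIII]{M}. This applies whenever $\rk_K\bG\geq2$ or $|S|\geq2$.

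(A3) If $\bU$ is a unipotent $K$-subgroup of $\bG$ with Lie algebra $\mathfrak u$, then each finite index subgroup of $G\cap\bU$ contains $\exp(\mathfrak u\cap M\fg_R)$ for some $M\in\N$.\\
To see (A3), clear the denominators in the polynomial map $\exp$ and then take a fixed power. It follows from (A2) that $\pi$ is finite as soon as $\pi(s)$ is a scalar for one $s\neq e$. If $\Om=1$, then a finite $\pi$ has finite image, since $G$ is not virtually abelian and so the kernel of $\pi$ is nontrivial.

Fix a maximal $K$-split torus of $\bG$. The corresponding root system is irreducible, though possibly not reduced. We write $\fg_\alpha$ for the root spaces and $\beta$ for the highest root. Let $\fg(j)$ be the eigenspace of the coroot $\beta^\vee$ for the eigenvalue $j$. Then
$$\fg=\fg(-2)\oplus\fg(-1)\oplus\fg(0)\oplus\fg(1)\oplus\fg(2) \ \ \text{and}\ \ \fg(\pm2)=\fg_{\pm\beta}.$$
Let $\bH$ be the unipotent group with Lie algebra $\fh=\fg(1)\oplus\fg(2)$. Let $\nu$ be a cocharacter of the torus which is a positive multiple of $\beta^\vee$, and let $\bL$ be its centralizer. Put $\fv=\fg(1)$ if this space is nonzero, and $\fv=\fg(2)$ otherwise. The logarithm followed by the projection onto $\fv$ is a surjective homomorphism $\theta:\bH\to\fv$, and there is $d\in\N$ such that
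\begin{align}\label{Eq:dilation}
\theta(\nu(t)u\nu(t)^{-1})=t^d\theta(u) \ \ \ (u\in\bH).
\end{align}
If $w\in\bG(K)$ represents the reflection in $\beta$, then $w^{-1}\nu(t)w=\nu(t)^{-1}$. The map $(u,l,u')\mapsto uwlu'$ is a $K$-isomorphism from $\bH\times\bL\times\bH$ onto a Zariski open set $\Cc\subseteq\bG$, which we call the {\it big cell}. We write
$$h=u_h\,w\,l_h\,u_h' \ \ \ (h\in\Cc).$$
For $\bG=PGL_3$, the group $\bH$ consists of the upper unitriangular matrices, $\theta(u)=(u_{12},u_{23})$, and one can take $\nu(t)=\mathrm{diag}(t,1,t^{-1})$.

\begin{lem}\label{L:roots}
Suppose that $\rk_K\bG\geq2$. Then there is a root $\gamma$ with $\fg_\gamma\subseteq\fg(-1)$ such that, with $\fb=\fg_\beta\oplus\fg_{\beta+\gamma}\oplus\fg_{\beta+2\gamma}$, the following hold:\\
$(i)$ $\fg_\gamma$ and $\fb$ are abelian, $[\fg_\gamma,\fb]\subseteq\fb$, and $\fg_{\beta+2\gamma}=0$ unless the root system has type $C_r$ or $BC_r$ (we regard $B_2$ as $C_2$);\\
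$(ii)$ For $0\neq z\in\fg_\beta$, the map $t\mapsto[t,z]$ is a bijection from $\fg_\gamma$ onto $\fg_{\beta+\gamma}$, and every element of $\fg_{\beta+2\gamma}$ has the form $[t,[t',z]]$ with $t,t'\in\fg_\gamma$;\\
$(iii)$ $\fv=\fg(1)$, and $[x,\fv]\neq0$ for every nonzero $x\in\fv$.
\end{lem}

\begin{proof}
In types $C_r$ and $BC_r$, we have $\beta=2e_1$ and we take $\gamma=e_2-e_1$. In the other types, the long roots form an irreducible system of rank at least two, and we take a long root $\gamma$ at the angle $2\pi/3$ from $\beta$. The only roots $i\beta+j\gamma$ with integers $i,j\geq0$ are $\gamma$, $\beta$, $\beta+\gamma$ and, in the first case, $\beta+2\gamma$. This proves (i).

Every nonzero $x\in\fg_\alpha$ lies in an $\mathfrak{sl}_2$-triple $(x,\alpha^\vee,x')$ with $x'\in\fg_{-\alpha}$ \cite[Chapter I]{Sel}. Hence $\ad x:\fg_{\alpha'}\to\fg_{\alpha'+\alpha}$ is bijective if $\langle\alpha',\alpha^\vee\rangle=-1$, and surjective if $\langle\alpha',\alpha^\vee\rangle=0$. We get (ii) by applying this to $(\alpha,\alpha')=(\beta,\gamma)$ and, in the first case, to $(\gamma,\beta+\gamma)$.

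Finally, $\fg(1)\supseteq\fg_{-\gamma}\neq0$. Take $0\neq z'\in\fg_{-\beta}$. As above, $\ad z':\fg(1)\to\fg(-1)$ is bijective. The Killing form $\kappa$ pairs $\fg(-1)$ with $\fg(1)$. Thus, for $0\neq x\in\fg(1)$, we have $\kappa(z',[x,y])=\kappa([z',x],y)\neq0$ for some $y\in\fg(1)$.
\end{proof}

\begin{defn}
We call a 2-cocycle $\Om:G\times G\to\T$ {\bf admissible} if, for every unipotent $K$-subgroup $\bU$ of $\bG$, its restriction to some finite index subgroup of $G\cap\bU$ is a coboundary.
\end{defn}

\begin{rem}\label{R:admissible}
A cocycle with values in the group $F$ of $m$-th roots of unity is admissible. Indeed, it defines a nilpotent central extension $\widetilde U$ of $U=G\cap\bU$ by $F$. By a lemma of Mal'cev, there is $M\in\N$ such that every product of $M$-th powers in $\widetilde U$ is an $m$-th power \cite[Chapter 6]{Seg}. Since $U$ is torsion-free, the subgroup generated by the $M$-th powers meets $F$ trivially. Its image in $U$ has finite index, because $U$ has a finite central series whose factors embed in finite dimensional $\Q$-vector spaces.
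\end{rem}

\section{Characters of unipotent subgroups}\label{S:characters}

In this section, we show that a representation which is not finite has many bounded characters on $G\cap\bH$, in the following sense.

\begin{defn}\label{D:rich}
An $\Om$-representation $\pi$ of $G$ is {\bf rich} if there are a finite index subgroup $H$ of $G\cap\bH$, a normalization of $\Om$ on $H$, and a character $\chi_0$ of $H$ such that, with $V=\theta(H)$,
$$\chi_\psi:=\chi_0\cdot(\psi\circ\theta)\in\Sigma(H) \ \ \ (\psi\in\widehat V).$$
Here $V$ is discrete, and $\widehat V$ is its compact dual group.
\end{defn}

We begin with the center of $\bH$. We identify an abelian unipotent group with its Lie algebra and write it additively.

\begin{lem}\label{L:center}
Suppose that $\rk_K\bG\geq2$, that $\Om$ is admissible, and that the $\Om$-representation $\pi$ is not finite. Then $G\cap\exp\fg_\beta$ has a finite index subgroup $Z_0$ on which $\Om$ is a coboundary and for which $\Sigma(Z_0)=\widehat{Z_0}$. If $\Om=1$, we can take $Z_0=G\cap\exp\fg_\beta$.
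\end{lem}

\begin{proof}
Let $\bU$ be the unipotent group with Lie algebra $\fg_\gamma\oplus\fb$. Normalize $\Om$ on a finite index subgroup $\Lambda$ of $G\cap\bU$, taking $\Lambda=G\cap\bU$ if $\Om=1$. Let $Y$, $B$ and $Z_0$ be the intersections of $\Lambda$ with $\fg_\gamma$, $\fb$ and $\fg_\beta$, respectively. By (A3), every vector in one of these spaces has a positive integer multiple in $\Lambda$. An element $t\in Y$ acts on $B$ by conjugation as $e^{\ad t}$, and this action preserves $\Sigma(B)$.

Suppose that the closed set $\Sigma(Z_0)$ is not all of $\widehat{Z_0}$. Then some continuous function on $\widehat{Z_0}$ has integral $1$ and vanishes on $\Sigma(Z_0)$. Approximating it by a trigonometric polynomial, we find a finite set $D\subseteq Z_0\setminus\{0\}$ and scalars $p_z$ such that
$$\Big|1+\sum_{z\in D}p_z\eta(z)\Big|\leq\frac12 \ \ \ (\eta\in\Sigma(Z_0)).$$
Put $c=(2\sum_z|p_z|)^{-1}$, and let $\mathfrak m$ be an invariant mean on $Y$.

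Take $\chi\in\Sigma(B)$. We apply the last inequality to $\eta(z)=\chi(e^{\ad t}z)$ and average over $t\in Y$. It follows that, for some $z\in D$, the function $F(t)=\chi(e^{\ad t}z)$ satisfies $|\mathfrak m(F)|\geq c$. There are two possibilities.

{\it Case I:} $\fg_{\beta+2\gamma}=0$. Then $F/F(0)$ is the character $t\mapsto\chi([t,z])$ of $Y$. Since its mean is nonzero,
\begin{align}\label{Eq:case I}
\chi([t,z])=1 \ \ \ (t\in Y).
\end{align}

{\it Case II:} $\fg_{\beta+2\gamma}\neq0$. For $t,t'\in Y$, we have
$$[t,[t',z]]=e^{\ad(t+t')}z-e^{\ad t}z-e^{\ad t'}z+z\in B.$$
Thus the functions $\varepsilon_{t'}(t)=\chi([t,[t',z]])$ form a group of characters of $Y$, and
$$F(t+t')F(0)=F(t)F(t')\varepsilon_{t'}(t).$$
The invariance of $\mathfrak m$ gives $|\mathfrak m(F\varepsilon_{t'})|=|\mathfrak m(F)|\geq c$ for every $t'$. Distinct characters are orthonormal with respect to $\mathfrak m$. Hence, by Bessel's inequality, this group has at most $c^{-2}$ elements. With $M=\lceil c^{-2}\rceil!$, we obtain
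\begin{align}\label{Eq:case II}
\chi(M[t,[t',z]])=1 \ \ \ (t,t'\in Y).
\end{align}

Now choose a nonzero vector in $\fg_{\beta+\gamma}$ in Case I, and in $\fg_{\beta+2\gamma}$ in Case II. By Lemma \ref{L:roots}(ii) and the finiteness of $D$, it has a positive integer multiple $y$ which, for every $z\in D$, can be written as $[t,z]$, respectively as $M[t,[t',z]]$, with $t,t'\in Y$. The element $y$ does not depend on $\chi$. By \eqref{Eq:case I} and \eqref{Eq:case II}, we have $\chi(y)=1$ for all $\chi\in\Sigma(B)$. Therefore $\pi(y)=1$ by Lemma \ref{L:bounded}(i), and $\pi$ is finite by (A2). This contradicts our hypothesis.
\end{proof}

Next we let the central character tend to the trivial one. In the limit, the Heisenberg group becomes commutative, while a symmetry created by its commutators remains.

\begin{prop}\label{P:rich}
Under the hypotheses of Lemma \ref{L:center}, $\pi$ is rich. If $\Om=1$, we can take $H=G\cap\bH$.
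\end{prop}

\begin{proof}
The commutator $[y,u]=yuy^{-1}u^{-1}$ of two elements of $\bH$ is central and equals $\exp[\theta(y),\theta(u)]$. Normalize $\Om$ on a finite index subgroup $H_0$ of $G\cap\bH$. Let $M$ be the index of $Z_0$ in $G\cap\exp\fg_\beta$, and put
$$H=\{u\in H_0:\theta(u)\in M\theta(H_0)\},\ \ \ V=\theta(H),\ \ \ Z=[H,H].$$
Since $\theta(H_0)$ lies in a finite dimensional $\Q$-vector space, $H$ has finite index in $H_0$. Moreover $Z\subseteq Z_0$, so that $\Sigma(Z)=\widehat Z$. If $\Om=1$, we take $H=H_0=G\cap\bH$.

Let $u\in H$ with $\theta(u)\neq0$. By Lemma \ref{L:roots}(iii) and (A3), $\{[y,u]:y\in H\}$ is a nontrivial, hence infinite, subgroup of $Z$. Its annihilator in $\widehat Z$ is therefore a null set. As $H$ is countable, we can choose a sequence $\eta_i\to1$ in $\widehat Z$ outside all these annihilators. For each $i$, the characters
\begin{align}\label{Eq:commutator characters}
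\theta(u)\mapsto\eta_i([y,u]) \ \ \ (y\in H)
\end{align}
form a subgroup of $\widehat V$ that separates the points of $V$. This subgroup is thus dense in $\widehat V$.

Let $\Ac$ be the closure of $\pi(\ell^1(H))$, and let $J_i$ be the closed ideal of $\Ac$ generated by the central elements $\pi(z)-\eta_i(z)1$, $z\in Z$. Lemma \ref{L:bounded}(ii), applied to $Z$ and $\eta_i$, gives a bounded functional on $\Ac$ that vanishes on $J_i$ but not at $1$. Hence $J_i\neq\Ac$, and
$$q_i(f)=\|\pi(f)+J_i\| \ \ \ (f\in\ell^1(H))$$
is a submultiplicative seminorm with $q_i(\delta_e)=1$ and $q_i(f)\leq\|\pi(f)\|\leq\|f\|_1$. For $y\in H$, we have $q_i(\delta_yf\delta_y^{-1})=q_i(f)$ and
$$\pi(\delta_yf\delta_y^{-1})=\sum_u f(u)\pi([y,u]u)\equiv\sum_u\eta_i([y,u])f(u)\pi(u) \pmod{J_i}.$$
Therefore
\begin{align}\label{Eq:twist invariance}
q_i((\psi\circ\theta)\cdot f)=q_i(f),
\end{align}
where the dot denotes the pointwise product, for all $\psi$ of the form \eqref{Eq:commutator characters}. By continuity, \eqref{Eq:twist invariance} holds for all $\psi\in\widehat V$.

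Now put $q=\limsup_i q_i$. This is again a submultiplicative seminorm with $q(\delta_e)=1$, and it satisfies \eqref{Eq:twist invariance}. In addition, $q(\delta_z-\delta_e)=\limsup_i|\eta_i(z)-1|=0$ for $z\in Z$. Hence the completion of $\ell^1(H)/\ker q$ is a nonzero commutative unital Banach algebra. Any multiplicative functional on it gives a character $\chi_0$ of $H$ with $|\sum_uf(u)\chi_0(u)|\leq q(f)$. Consequently,
$$\Big|\sum_uf(u)\chi_\psi(u)\Big|\leq q((\psi\circ\theta)\cdot f)=q(f)\leq\|\pi(f)\| \ \ \ (\psi\in\widehat V).$$
\end{proof}

\section{Rigidity of representations}\label{S:rigidity}

In this section, we prove our main theorem. We first observe that it is enough to check \eqref{Eq:dominant} for functions whose support, apart from the identity, is in general position.

\begin{lem}\label{L:generic}
Let $\pi$ be an $\Om$-representation of $G$. Suppose that there are a nonempty Zariski open set $\Oc\subseteq\bG$ and $c>0$ such that
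\begin{align}\label{Eq:generic}
\|\pi(\delta_e-f_1)\|\geq c
\end{align}
whenever $f_1$ has finite support contained in $G\cap\Oc$. Then $\pi$ is dominant.
\end{lem}

\begin{proof}
Let $r=\dim\bG$. We claim that a product $C_1\cdots C_r$ of nontrivial conjugacy classes of $\bG(\overline K)$ is Zariski dense. Let $X_0=\{e\}$, and let $X_j$ be the closure of $C_1\cdots C_j$. These sets are irreducible. If $\dim X_j=\dim X_{j-1}$, then $X_{j-1}s=X_j$ for every $s\in C_j$. In this case, $X_{j-1}$ is invariant under right translation by the nontrivial normal subgroup generated by $C_jC_j^{-1}$, and so $X_{j-1}=\bG$ by simplicity. Hence the dimension increases until it reaches $r$, which proves the claim.

Now let $f$ be finitely supported with $f(e)=1$, and let $D$ be the support of $\delta_e-f$. Then $e\notin D$. By the claim, for each $(s_1,\ldots,s_r)\in D^r$, the condition
$$(x_1s_1x_1^{-1})\cdots(x_rs_rx_r^{-1})\in\Oc$$
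defines a nonempty open subset of $\bG^r$. By (A1), there is $(x_1,\ldots,x_r)\in G^r$ satisfying all these conditions. Then
$$f_1=(\delta_e-\delta_{x_1}f\delta_{x_1}^{-1})\cdots(\delta_e-\delta_{x_r}f\delta_{x_r}^{-1})$$
is supported in $\Oc$. Expanding the product, we get
$$c\leq\|\pi(\delta_e-f_1)\|\leq(1+\|\pi(f)\|)^r-1.$$
Thus $\|\pi(f)\|\geq(1+c)^{1/r}-1$, and \eqref{Eq:dominant} holds.
\end{proof}

\subsection{Averaging on the big cell}

Let $\pi$ be rich, with $H$, $V$ and $\chi_\psi$ as in Definition \ref{D:rich}. We define
\begin{align}\label{Eq:seminorm}
N(f)=\int_{\widehat V}\ \sup_{\varphi\in\Bc_\pi(\chi_\psi)}|\varphi(f)|\ d\psi \ \ \ (f\in\ell^1(G,\Om)),
\end{align}
where $d\psi$ is the normalized Haar measure. The pairs $(\psi,\varphi)$ with $\varphi\in\Bc_\pi(\chi_\psi)$ form a compact set, so the integrand is upper semicontinuous. Clearly $N$ is a seminorm, and by Lemma \ref{L:bounded}(ii),
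\begin{align}\label{Eq:seminorm bounds}
N(f)\leq\|\pi(f)\| \ \ \text{and}\ \ N(\delta_e)=1.
\end{align}

\begin{lem}\label{L:seminorm}
Let $\pi$ be rich. Then:\\
$(i)$ If $N(\delta_g)=0$ for all $g\in G\cap\Cc$, then $\pi$ is dominant;\\
$(ii)$ Let $h\in G$, and let $b_j,b_j'\in H$ and $\zeta_j\in\T$ for $1\leq j\leq J$. If the sequence $\theta(b_jb_j')$ takes no value more than twice, then
$$N\Big(\sum_{j=1}^J\zeta_j\delta_{b_jhb_j'}\Big)\leq\sqrt{2J}.$$
\end{lem}

\begin{proof}
(i) By \eqref{Eq:seminorm bounds}, the hypothesis of Lemma \ref{L:generic} holds with $\Oc=\Cc$ and $c=1$.

(ii) The element $\delta_{b_jhb_j'}$ is a unimodular multiple of $\delta_{b_j}\delta_h\delta_{b_j'}$, and $|\varphi(\delta_h)|\leq1$ for $\varphi\in\Bc_\pi$. Hence the integrand in \eqref{Eq:seminorm} is at most $|\sum_j\zeta_j'\psi(\theta(b_jb_j'))|$, where the numbers $\zeta_j'\in\T$ do not depend on $\psi$. By the orthogonality of characters, this function has norm at most $\sqrt{2J}$ in $L^2(\widehat V)$.
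\end{proof}

The hypothesis of part (i) can fail in a general Banach space. The next proposition is the main step of our argument. It shows that this failure can itself be used to bound $\pi$ from below.

\begin{prop}\label{P:dominant}
Suppose that $|S|\geq2$. Then every rich $\Om$-representation $\pi$ of $G$ is dominant.
\end{prop}

\begin{proof}
By Lemma \ref{L:seminorm}(i), we may assume that $c:=N(\delta_g)>0$ for some $g\in G\cap\Cc$. The set
$$\Oc=\{s\in\bG : sg\in\Cc \text{ and } \theta(u_{sg})\neq\theta(u_g)\}$$
is nonempty and Zariski open. We will verify \eqref{Eq:generic} for this $\Oc$ and this $c$.

Choose a unit $\lambda\in R$ of infinite order. Replacing it with a power, we may assume that $a=\nu(\lambda)$ belongs to $G$. For $h\in G\cap\Cc$ and $k\in\N$, define elements of $\bH(K)$ by
$$v_k(h)=a^ku_ha^{-k}u_h^{-1} \ \ \text{and}\ \ v_k'(h)=(u_h')^{-1}a^{-k}u_h'a^k.$$
Since $w$ inverts $a$ and $l_h$ commutes with $a$, we have $a^kwl_ha^k=wl_h$. Therefore
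\begin{align}\label{Eq:slide}
a^kha^k=v_k(h)\,h\,v_k'(h).
\end{align}
The vectors $\log v_k(h)$ and $\log v_k'(h)$ are the values at $\lambda^k$ and $\lambda^{-k}$ of two polynomials with coefficients in $\fh$ that vanish at $1$. Also $\lambda$ has finite order modulo every positive integer. Hence, by (A3), both $v_k(h)$ and $v_k'(h)$ belong to $H$ whenever $k$ is divisible by a certain integer depending on $h$.

Now let $f_1$ have finite support $D\subseteq G\cap\Oc$. Choose $m\in\N$ such that $v_k(h),v_k'(h)\in H$ for all $k\in m\N$ and all $h\in\{g\}\cup Dg$. For $k\in m\N$, put $x_k=v_k(g)^{-1}a^k\in G$. By \eqref{Eq:slide} applied to $g$,
$$x_k^{-1}g=g\,a^kv_k'(g)^{-1}.$$
Fix $s\in D$ and put $h=sg$. Using \eqref{Eq:slide} once more, we obtain
$$x_ksx_k^{-1}g=v_k(g)^{-1}a^kha^kv_k'(g)^{-1}=b_k\,h\,b_k',$$
where $b_k=v_k(g)^{-1}v_k(h)$ and $b_k'=v_k'(h)v_k'(g)^{-1}$ belong to $H$. By \eqref{Eq:dilation},
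$$\theta(b_kb_k')=(\lambda^{dk}-1)\big(\theta(u_h)-\theta(u_g)\big)+(\lambda^{-dk}-1)\big(\theta(u_h')-\theta(u_g')\big).$$
We have $\theta(u_h)\neq\theta(u_g)$ because $s\in\Oc$. Thus prescribing the value of $\theta(b_kb_k')$ imposes a quadratic equation on $\lambda^{dk}$, and so no value is taken more than twice. Since $\delta_{x_k}\delta_s\delta_{x_k}^{-1}\delta_g$ is a unimodular multiple of $\delta_{b_khb_k'}$, Lemma \ref{L:seminorm}(ii) shows that the operators
$$T_Jf=\frac1J\sum_{j=1}^J\delta_{x_{jm}}\,f\,\delta_{x_{jm}}^{-1}\,\delta_g \ \ \ (f\in\ell^1(G,\Om))$$
satisfy $N(T_J\delta_s)\leq\sqrt{2/J}$ for every $s\in D$.

On the other hand, $T_J\delta_e=\delta_g$, and $N(T_Jf)\leq\|\pi(T_Jf)\|\leq\|\pi(f)\|$ for every $f$. Hence
\begin{eqnarray*}
c=N(T_J\delta_e)&\leq& N(T_J(\delta_e-f_1))+N(T_Jf_1)\\
&\leq&\|\pi(\delta_e-f_1)\|+\|f_1\|_1\sqrt{2/J}.
\end{eqnarray*}
Letting $J\to\infty$ gives \eqref{Eq:generic}, and Lemma \ref{L:generic} completes the proof.
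\end{proof}

Combining Propositions \ref{P:rich} and \ref{P:dominant}, we obtain our main result.

\begin{thm}\label{T:main}
Let $\bG$ be a connected, absolutely simple, adjoint group over a number field $K$ with $\rk_K\bG\geq2$. Let $G\subseteq\bG(K)$ be an $S$-arithmetic subgroup with $|S|\geq2$, and let $\Om$ be an admissible 2-cocycle on $G$. Then every $\Om$-representation of $G$ on a Banach space is either finite or dominant.
\end{thm}

\begin{exm}
(i) Let $R=\Z[1/p]$ or $R=\Z[\sqrt2]$. The theorem applies to $PSL_n(R)$ for $n\geq3$, to $PSp_{2n}(R)$ for $n\geq2$, and to their subgroups of finite index.

(ii) Consider a connected semisimple Lie group with trivial center, no compact factors, and at least two simple factors. By the arithmeticity theorem \cite[Chapter IX]{M}, each irreducible lattice in it is arithmetic. The theorem applies to all those of $\Q$-rank at least two.
\end{exm}

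\subsection{Two further cases}\label{S:further}

The assumption on the rank was used only in Proposition \ref{P:rich}, and the one on $S$ only in Proposition \ref{P:dominant}. We now give a substitute for each of them.

\begin{thm}\label{T:SL2}
Let $M\in\N$ have at least two distinct prime divisors. Then every bounded representation $\pi$ of $G=PSL_2(\Z[1/M])$ on a Banach space is either finite or dominant.
\end{thm}

\begin{proof}
Here $\bG=PGL_2$, and $\theta$ identifies $H=G\cap\bH$ with $R=\Z[1/M]$. Conjugation by diagonal matrices shows that $\Sigma(H)$ is invariant under multiplication by $p^{\pm2}$ for all primes $p\mid M$. Hence the closed set $X=\{\chi(1):\chi\in\Sigma(H)\}\subseteq\T$ is invariant under the maps $\zeta\mapsto\zeta^{p^2}$. By Furstenberg's theorem \cite[Part IV]{F}, a closed subset of $\T$ that is invariant under two multiplicatively independent power maps is either $\T$ or a finite set of roots of unity.

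If $X$ is finite, then some nonzero integer is annihilated by all of $\Sigma(H)$, and $\pi$ is finite by Lemma \ref{L:bounded}(i) and (A2). If $X=\T$, then by invariance $\Sigma(H)$ restricts onto the dual of $M^{-2k}\Z$ for every $k$. Hence $\Sigma(H)$ is dense in $\widehat R$, and so it equals $\widehat R$. Thus $\pi$ is rich, and Proposition \ref{P:dominant} applies.
\end{proof}

A Banach space is {\it super-reflexive} if all its ultrapowers are reflexive. This property is preserved by equivalent norms and holds for every uniformly convex space.

\begin{thm}\label{T:superreflexive}
Suppose that $\rk_K\bG\geq2$ and that the root system is not of type $C_r$ or $BC_r$. Let $S$ be arbitrary; for example, let $G=PSL_n(\Z)$ with $n\geq3$. Then every bounded representation $\pi$ of $G$ on a super-reflexive Banach space $E$ is either finite or dominant.
\end{thm}

\begin{proof}
Suppose that $\pi$ is not finite. By Proposition \ref{P:rich}, it is rich with $H=G\cap\bH$. By Lemma \ref{L:seminorm}(i), it suffices to show that $N(\delta_g)=0$ for $g\in G\cap\Cc$. Put
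$$B=G\cap\exp\fb \ \ \text{and}\ \ Y=G\cap u_g(\exp\fg_\gamma)u_g^{-1}.$$
By our assumption on the type, $\fb=\fg_\beta\oplus\fg_{\beta+\gamma}$ is an ideal of $\fh$. Hence $B\subseteq H$, and the infinite group $Y$ normalizes $B$. Also $Y\subseteq gHg^{-1}$, since $\fg_\gamma\subseteq\fg(-1)$. Fix $0\neq z\in B\cap\fg_\beta$. For $y=u_g\exp(t)u_g^{-1}\in Y$, we have $\theta(yzy^{-1})=[t,z]$. These elements of the torsion-free group $V$ are distinct by Lemma \ref{L:roots}(ii). Thus, for almost every $\psi$, the characters
$$\chi^y(b)=\chi_\psi(yby^{-1}) \ \ \ (y\in Y)$$
of $B$ are distinct. Fix such a $\psi$, write $\chi=\chi_\psi$, and suppose that $|\varphi(\delta_g)|>c>0$ for some $\varphi\in\Bc_\pi(\chi)$.

Let $(F_j)$ be a two-sided F{\o}lner sequence in $H$, and put $e_j=|F_j|^{-1}\sum_{u\in F_j}\overline{\chi(u)}\delta_u$. Since $\varphi(e_j\delta_ge_j)=\varphi(\delta_g)$, there are unit vectors $\xi_j\in E$ with $\|\pi(e_j\delta_ge_j)\xi_j\|>c$. Let $\xi$ be the class of $(\pi(\delta_ge_j)\xi_j)_j$ in an ultrapower of $E$ along a free ultrafilter. It is an eigenvector for $gHg^{-1}$, and hence for $Y$.

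The ultrapower is reflexive. So, for each $\eta\in\widehat B$, the mean ergodic theorem gives a contractive projection $P_\eta$ onto the $\eta$-eigenspace of $B$. If $k$ is a convex combination of the elements $\overline{\chi(b)}\delta_b$, $b\in B$, then $\|e_jk-e_j\|_1\to0$, and therefore $\|\pi(k)\xi\|\geq c$. Thus $\|P_{\chi|_B}\xi\|\geq c$. As $P_{\chi^y}=\pi(y)^{-1}P_{\chi|_B}\pi(y)$, we have $\|P_\eta\xi\|\geq c$ for infinitely many $\eta$.

By the Jacobs--de Leeuw--Glicksberg decomposition \cite{dLG}, $\xi$ is the sum of a vector in the closed span of the eigenvectors of $B$ and a vector annihilated by every $P_\eta$. Approximating the first by a finite sum of eigenvectors, we see that $\|P_\eta\xi\|<c$ for all but finitely many $\eta$. This contradiction shows that $N(\delta_g)=0$.
\end{proof}

\section{Closed ideals and the Wiener property}\label{S:ideals}

In this section, we apply the preceding results to convolution algebras. We assume that $G$ and $\Om$ are as in Theorem \ref{T:main}, or that $G$ is as in Theorem \ref{T:SL2} and $\Om=1$.

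\subsection{Twisted group algebras}

\begin{thm}\label{T:ideals}
Let $\Ac$ be a Banach algebra with continuous inclusions $\ell^1(G,\Om)\subseteq\Ac\subseteq\ell^\infty(G)$, where $\ell^1(G,\Om)$ is a dense subalgebra. Then every nonzero proper closed ideal $I$ of $\Ac$ has finite codimension, and is the kernel of a finite unitary $\Om$-representation on a finite dimensional space.
\end{thm}

\begin{proof}
Let $\pi$ be the $\Om$-representation of $G$ on $\Ac/I$ by left multiplication. If $\pi$ were dominant, there would be $C>0$ with $\|f\|_\infty\leq C\|f+I\|_{\Ac/I}$ for all $f\in\ell^1(G,\Om)$. By density, this would hold for all $f\in\Ac$, forcing $I=\{0\}$. Hence $\pi$ is finite, and the group $\T\pi(G)$ is a finite union of circles. The orbit of $\delta_e+I$ spans a dense subspace of $\Ac/I$, and so $\Ac/I$ is finite dimensional. The compact group $\T\pi(G)$ preserves an inner product on it. Finally, $\Ac$ is unital, so $I$ is the kernel of its action on $\Ac/I$.
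\end{proof}

\begin{cor}\label{C:synthesis}
$(i)$ The algebra $\ell^1(G,\Om)$ has spectral synthesis. In particular, it has the Wiener property and all its closed ideals are self-adjoint.\\
$(ii)$ The same holds for $\ell^1(\widetilde G)$ if $\widetilde G$ is a central extension, by a finite group, of a group $G$ as in Theorem \ref{T:main}.
\end{cor}

\begin{proof}
(i) A finite dimensional unitary $\Om$-representation is a direct sum of irreducible ones, so Theorem \ref{T:ideals} deals with the nonzero ideals. The regular $\Om$-representation is faithful on $\ell^1(G,\Om)$. Hence the irreducible $*$-representations separate points, which deals with the zero ideal.

(ii) The characters of the finite central subgroup split $\ell^1(\widetilde G)$ into a finite direct sum of twisted group algebras of $G$. Their cocycles are admissible by Remark \ref{R:admissible}, and we apply (i) to each summand.
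\end{proof}

\begin{exm}
(i) Let $G=SL_3(\Z[1/p])$. Each finite quotient of $G$ is a quotient of $SL_3(\Z/q\Z)$ for some $q$ prime to $p$ \cite{BMS}. We thus have the following Tauberian theorem. The two-sided translates of $f\in\ell^1(G)$ span a dense subspace if and only if $\sum_sf(s)\rho(s)\neq0$ for every irreducible representation $\rho$ of each of these finite groups.

(ii) Let $n\geq2$, and let $\widetilde G$ be the preimage of $Sp_{2n}(\Z[1/p])$ in the connected triple cover of $Sp_{2n}(\R)$. It is a finite central extension of $G=PSp_{2n}(\Z[1/p])$. Let $\Om$ be the cocycle on $G$ given by a central character that is nontrivial on the kernel $\Z/3\Z$ of the cover. By a theorem of P. Deligne \cite{D}, this kernel lies in every finite index subgroup of the preimage of $Sp_{2n}(\Z)$. Since finitely generated linear groups are residually finite, $G$ has no finite dimensional $\Om$-representation. Hence $\ell^1(G,\Om)$ is simple, and so is every algebra $\Ac$ as in Theorem \ref{T:ideals}.
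\end{exm}

\subsection{Twisted Orlicz algebras}

Let $\tau$ be the word length on $G$ for a finite symmetric generating set. We consider the weights
\begin{align}\label{Eq:weight}
\sg(s)=e^{\rho(\tau(s))} \ \ \ (s\in G),
\end{align}
where $\rho:[0,\infty)\to[0,\infty)$ is nondecreasing and subadditive, $\rho(0)=0$, and $\rho(t)/t\to0$ as $t\to\infty$. They include the polynomial weights $(1+\tau)^b$, $b\geq0$, and the subexponential weights $e^{C\tau^\alpha}$, $0<\alpha<1$.

Let $(\Phi,\Psi)$ be complementary Young functions, with $\Phi$ finite, continuous and positive on $(0,\infty)$. Let $\om$ be a symmetric weight such that
\begin{align}\label{Eq:Orlicz weight}
\om(st)\leq C(\om(s)+\om(t)) \ \ (s,t\in G)\ \ \ \text{and}\ \ \ 1/\om\in\ell^\Psi(G).
\end{align}
By \cite[Lemma 4.4 and Theorem 4.5]{OS}, the space $\ell^\Phi_{\sg\om}(G,\Om)=\{f:f\sg\om\in\ell^\Phi(G)\}$ is a Banach $*$-algebra under the twisted convolution. It is contained in $\ell^1_\sg(G,\Om)=\{f:f\sg\in\ell^1(G)\}$, and each of its elements has the same spectral radius in the two algebras.

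\begin{thm}\label{T:Orlicz}
Let $\sg$ and $\om$ be as in \eqref{Eq:weight} and \eqref{Eq:Orlicz weight}. Then $\ell^1_\sg(G,\Om)$ and the twisted Orlicz algebra $\ell^\Phi_{\sg\om}(G,\Om)$ have the Wiener property.
\end{thm}

\begin{proof}
Take $f\in\ell^1_\sg(G,\Om)$ and $\varepsilon>0$, and choose $m$ with $\sum_{\tau(s)>m}|f(s)|\sg(s)<\varepsilon$. The properties of $\rho$ give
$$\sg(s_1\cdots s_n)\leq e^{\rho(nm)}\prod_{i:\,\tau(s_i)>m}\sg(s_i) \ \ \ (s_1,\ldots,s_n\in G).$$
Hence $\|f^n\|_{1,\sg}\leq e^{\rho(nm)}(\|f\|_1+\varepsilon)^n$. It follows that, if $\Ac$ is either of the two algebras, the spectral radius in $\Ac$ of any $f\in\Ac$ is at most $\|f\|_1$.

Let $I$ be a proper ideal of $\Ac$. Then $I$ contains no $f$ with $\|\delta_e-f\|_1<1$, as such an $f$ is invertible in $\Ac$. Since $\Ac$ is dense in $\ell^1(G,\Om)$, the closure of $I$ in $\ell^1(G,\Om)$ is a proper closed ideal. By Corollary \ref{C:synthesis}, it is annihilated by an irreducible $*$-representation. The restriction of this representation to $\Ac$ is topologically irreducible, again by density.
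\end{proof}

\begin{exm}
Let $\Psi$ be a finite Young function with $\Psi(y)=e^{-1/y}$ near $0$ and $\Psi(y)/y\to\infty$ as $y\to\infty$, and let $\om=1+\tau$. The growth of $G$ is at most exponential, so $\sum_s\Psi(c/\om(s))<\infty$ for small $c>0$. Thus \eqref{Eq:Orlicz weight} holds, and Theorem \ref{T:Orlicz} applies to the complementary function $\Phi$, which behaves like $x/\ln(1/x)$ near $0$. When $\Om=1$, none of the algebras in Theorem \ref{T:Orlicz} is symmetric. Indeed, $G$ is not amenable, so by \cite{SW} some finitely supported self-adjoint function has non-real spectrum already in $\ell^1(G)$.
\end{exm}

\end{document}
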